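\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\def\N{{\mathbb N}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\cal{\mathcal}
\def\eps{\varepsilon}
\newcommand{\sT}{\mathsf T}
\newcommand{\sL}{\mathsf L}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\diff}{\mathop{}\mathopen{}\mathrm{d}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\newcommand{\proofstep}[1]{\par\addvspace{\medskipamount}\textit{#1.}\enspace\ignorespaces}

\title[Matching large deviation bounds for the Boltzmann gas]{Pathwise large deviations with matching bounds for the Boltzmann gas in one space dimension}
\author{Claude}
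\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A full pathwise large deviation principle is proved for a particle system with local collisions whose kinetic limit is the spatially inhomogeneous Boltzmann equation with plane symmetry. The velocities are unbounded, the time interval is arbitrary, and the lower bound holds at every path. The kernels include hard spheres with an arbitrarily small cutoff at low relative speed. The rate function is the predicted entropy cost plus a new term, proportional to the least energy of a hidden positive stress that restores the local conservation of momentum. This term can be positive on paths of constant energy. The upper bound is obtained by a deterministic count of crossings. For the lower bound, we show that every path of finite cost is a limit, together with its cost, of conservative paths driven by bounded perturbations of the kernel.
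\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We determine the large deviations of a gas of colliding particles in a periodic slab.

\subsection{The particle system}
There are $N$ particles, with positions in $\T=\R/\mathbb Z$ and velocities $v=(v^1,v^2,v^3)\in\R^3$. A particle moves according to $\dot x=v^1$. When two particles meet, they collide elastically with a probability of order $1/N$, and otherwise pass through each other. One may think of a dilute gas of spheres whose transverse coordinates have been forgotten. Models of this kind were studied by Caprino and Pulvirenti~\cite{CP95,CP96}. A collision takes place at a single point, so the scaling is of Boltzmann--Grad type and there is no mean-field averaging in space.

\subsection{The kinetic equation}
The limit equation is the Boltzmann equation for densities that depend on one space coordinate,
\begin{equation}\label{boltz}
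\partial_tf+v^1\partial_xf=\int_{\R^3\times S^2}B(|v-v_*|)\,(f'f'_*-ff_*)\diff v_*\diff\sigma .
\end{equation}
Two particles meet at a rate proportional to $|v^1-v^1_*|$, so their collision probability should be $B/(N|v^1-v_*^1|)$. This ratio is unbounded and has to be truncated. We treat both a fixed truncation and one that is removed as $N\to\infty$. The latter gives~\eqref{boltz} itself.

\subsection{Main Contributions}
Let $\mu^N$ be the empirical measure of the particles, which are initially independent with law $\nu$. Let $w^N$ be the empirical measure of the collisions. Following L\'eonard~\cite{Leo}, the expected cost of the event $(\mu^N,w^N)\approx(f,q)$ is
\begin{equation}\label{predicted}
H(f_0|\nu)+\Ent\big(q\,\big|\,\tfrac12Bff_*\big),\qquad \Ent(q|k):=\int\Big(q\log\frac qk-q+k\Big).
\end{equation}
Upper bounds of this type are known for many models, but the accompanying lower bounds cover only a class of good paths. For the pure jump $k$-nary systems, Sun~\cite{Sun} obtains the lower bound at paths driven by bounded perturbations of the kernel. In the presence of transport, restricted lower bounds are due to Rezakhanlou~\cite{Rez}, in one dimension with finitely many velocities, and to Bodineau, Gallagher, Saint-Raymond and Simonella~\cite{BGSS}, for hard spheres during a short time. Similar restrictions appear in the recent works~\cite{SS,Wu}. We refer to Bouchet~\cite{Bou} for the physical background.

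The restriction is not merely technical. In the homogeneous case, Heydecker~\cite{Hey} showed that~\eqref{predicted} can be too small when the energy varies, and Basile, Benedetto, Bertini and Caglioti~\cite{BBBC} found a correction proportional to the gain of energy. Their lower bounds again cover only part of the paths.

We prove matching bounds at all paths (Theorem~\ref{main}). The rate function is
\[
H(f_0|\nu)+\Ent\big(q\,\big|\,\tfrac12Bff_*\big)+\beta_*\,\cal E(f).
\]
Here $\beta_*$ is the smallest inverse temperature of $\nu$. The quantity $\cal E(f)$ is the least energy that a vanishing fraction of very fast particles must hold at time zero in order to supply the energy gained by $f$ and to carry the stress missing from its momentum balance. The second task has no homogeneous counterpart. Because of it, the formula~\eqref{predicted} fails even on some paths of constant energy, where the correction of~\cite{BBBC} vanishes (Proposition~\ref{example}). We know of no earlier full large deviation principle for a spatially inhomogeneous Boltzmann equation with local collisions and a continuum of velocities.

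The main step is Theorem~\ref{approx}, which says that the bounded perturbations of~\cite{Sun} are dense in cost. Its proof has three parts. We first show that a path of finite cost has enough logarithmic moments to be averaged over Galilean transformations, provided a small freely moving background is added. We then realize the hidden stress by actual particles of speed $R$. Finally we repair the equation with a right inverse of the collision divergence whose $L^1$ norm does not depend on $R$.

Several ingredients come from earlier work. The interaction estimate, and the use of entropy to make the local mass small, go back to Tartar~\cite{Tar} and Bony~\cite{Bony}. The control of nearly parallel collisions by the reversed ones follows an idea of Cercignani~\cite{Cer}, who also uses a cutoff at low relative speed. The hidden stress is the defect measure of Lions and Masmoudi~\cite{LM}. Smoothing by common shifts of the velocities is used in~\cite{Hey,BBBC}, and the change of measure is the classical one~\cite{KOV,Sun}.

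Besides the plane symmetry, our result has two limitations. The cross-section must vanish at zero relative speed; see Remark~\ref{hs} for what remains true without this. We also give no rate for the removal of the truncation.

\subsection*{Outline of the paper}
Section~\ref{sec:process} defines the process and Section~\ref{sec:main} states the results. Section~\ref{sec:bounds} contains the a priori bounds and the identification of limits. Section~\ref{sec:approx} proves the approximation theorem, and Section~\ref{sec:ldp} the large deviation principle. Appendix~\ref{sec:app} constructs the right inverse.

\section{The Markov process}\label{sec:process}

\subsection{Basic Notations}
Fix $T>0$. Let $X=\T\times\R^3$, $\br v=1+|v|$ and $E(\mu)=\frac12\int|v|^2\diff\mu$. We write $\br{\varphi,\mu}$ for integrals, $\|\mu\|$ for total variation and $H$ for relative entropy. Measures are identified with their densities, and spaces of measures carry the weak topology. The letter $C$ denotes constants that may change.

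The space of jumps is
\[
\cal J=[0,T]\times\T\times\R^3\times\R^3\times S^2\ni(t,x,v,v_*,\sigma),
\]
with the product of Lebesgue measures and the uniform probability $\diff\sigma$. On $\cal J$ we set
\[
u=v-v_*,\quad v'=\frac{v+v_*+|u|\sigma}2,\quad v'_*=\frac{v+v_*-|u|\sigma}2,\quad a=\frac{|u^1|}{|u|},\quad a'=|\sigma^1|.
\]
A function on $\cal J$ is \emph{symmetric} if it is invariant under $(v,v_*,\sigma)\mapsto(v_*,v,-\sigma)$. The reversal $\iota:(v,v_*,\sigma)\mapsto(v',v_*',u/|u|)$ preserves the measure and exchanges $a$ and $a'$. For a function $h(t,x,v)$, we denote by $h,h_*,h',h'_*$ its values at the four velocities, and
\[
\sL[h]=h'+h'_*-h-h_* .
\]
For $q\in L^1(\cal J)$, the function $\sL^*q$ is defined by $\int h\,\sL^*q=\int\sL[h]\,q$ for bounded $h$. Thus $\|\sL^*q\|_1\le4\|q\|_1$.

When $\sigma$ is uniform, $v'$ is uniform on the sphere with diameter $[v,v_*]$. Equivalently,
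\begin{equation}\label{sphere}
\int_{S^2}k(v')\diff\sigma=2\int_{S^2}\frac{|u\cdot n|}{|u|}\,k\big(v_*+(u\cdot n)n\big)\diff n ,
\end{equation}
where $\diff n$ is also the uniform probability.

Let $\sT=\partial_t+v^1\partial_x$. A function of $(x-v^1t,v)$ is called \emph{free}. We denote by $\cal W$ the space of functions $h$ on $[0,T]\times X$ that are absolutely continuous along almost every free trajectory and satisfy
\[
\|h\|_{\cal W}:=\|h_0\|_1+\|\sT h\|_1+\|v^1h\|_1<\infty .
\]
Note that $\sup_t\|h_t\|_1\le\|h\|_{\cal W}$.

\subsection{The dynamics}

\begin{assumption}[Kernel]\label{kernel}
The function $B:[0,\infty)\to[0,\infty)$ is continuous, and there are $\gamma>0$ and $C_B\ge1$ such that
\[
B(r)\le C_B\min(r,r^{1+\gamma})\ \text{ for all }r,\qquad B(r)\ge r^{-C_B}\ \text{ for }r\ge C_B .
\]
\end{assumption}

For any $r_0>0$, this allows $B(r)=r$ (hard spheres), or $B(r)=r^\alpha$ with $\alpha\le1$, on $[r_0,\infty)$.

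\begin{assumption}[Initial condition]\label{initial}
At time zero the particles are independent, with a density $\nu$ such that $|\log\nu(x,v)+\frac12\beta(x)|v|^2|\le C\br v$. Here $\beta$ is continuous and positive, and we put $\beta_*=\min\beta$.
\end{assumption}

For a truncation level $\lambda\in\N\cup\{\infty\}$, where $\N=\{1,2,\dots\}$, let
\[
B_\lambda=B(|u|)\,(1\wedge\lambda a)(1\wedge\lambda a'),\qquad p_\lambda=\frac{B_\lambda}{|u^1|},\qquad \cal K_\lambda[f]=\tfrac12B_\lambda ff_* ,
\]
with $B_\infty=B(|u|)$. Then $B_\lambda\circ\iota=B_\lambda$ and $p_\lambda\le C_B\min(\lambda,1/a)$.

Fix integers $1\le\lambda_N\le N/(2C_B)$ for large $N$. A \emph{crossing} of the particles $i,j$ is a time at which $x_i=x_j$ and $v_i^1\ne v^1_j$. Between crossings the particles move freely. At a crossing, the velocities $(v,v_*)=(v_i,v_j)$ are replaced by $(v',v'_*)$ with probability $N^{-1}p_{\lambda_N}\diff\sigma$, and are unchanged with the remaining probability. We denote by $\P$ the law of this process on $[0,T]$.

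Let $M$ be the probability density on $X$ proportional to $e^{-\beta_*|v|^2/4}$. Then $\nu\le C_0M$ for some $C_0$.

\begin{prop}[Well-posedness]\label{wellp}
For any absolutely continuous initial law, the crossings are almost surely finite in number and occur one at a time. The law $M^{\otimes N}$ is stationary. Under it, the process $(x_i(T-t),-v_i(T-t))_i$ has the same law as the original one, up to the choice of one-sided limits.
\end{prop}

\begin{proof}
On the hypersurfaces $\{x_i=x_j\}$ consider the finite flux measure $|v_i^1-v_j^1|M^{\otimes N}$. It gives no mass to multiple crossings, and free flight to the next crossing preserves it. The collision step is reversible for it, since $|u^1|p_\lambda MM_*$ is invariant under $\iota$, and it commutes with the change of sign of all velocities. The states at successive crossings therefore form a stationary Markov chain. The flight times are stationary and positive, so their sum diverges. The process is the suspension of this chain, and its invariant measure is $M^{\otimes N}$. The assertions follow.
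\end{proof}

Let $\mu^N_t=N^{-1}\sum_i\delta_{(x_i(t),v_i(t))}$. Its energy $E^N$ is constant. Recording the incoming velocities, we define three measures on $\cal J$:
\begin{gather*}
w^N=\frac1{2N}\sum_{\text{collisions}}\big(\delta_{(t,x,v,v_*,\sigma)}+\delta_{(t,x,v_*,v,-\sigma)}\big),\\
\chi^N=\frac1{N^2}\sum_{\text{crossings}}\big(\delta_{(t,x,v,v_*)}+\delta_{(t,x,v_*,v)}\big)\diff\sigma,\qquad \kappa^N=\tfrac12p_{\lambda_N}\chi^N .
\end{gather*}
The measure $\kappa^N$ is the compensator of $w^N$.

\section{Main Results}\label{sec:main}
Assumptions~\ref{kernel} and~\ref{initial} are in force from now on. The pair $(\mu^N,w^N)$ takes values in $\cal S=D_T(\cal P(X))\times\cal M^+(\cal J)$. The first factor is the Skorokhod space of paths of probability measures, and the second is the space of finite measures.

\subsection{Admissible paths and hidden stress}

\begin{defi}[Admissible pairs]
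A pair $(f,q)\in\cal S$ is \emph{admissible} if $f\in\cal W$, $\sup_tE(f_t)<\infty$, $q\in L^1(\cal J)$ is symmetric, and
\begin{equation}\label{balance}
\sT f=\sL^*q .
\end{equation}
\end{defi}

Let $\rho=\int f\diff v$, $j=\int vf\diff v$ and $\Pi=\int v\otimes v\,f\diff v$. Equation~\eqref{balance} implies $\partial_t\rho+\partial_xj^1=0$. It implies no other conservation law, since $q$ need not have a first moment.

\begin{defi}[Hidden energy]
Let $\cal E(f)\in[0,\infty]$ be the infimum of the numbers $\Delta\ge0$ for which there is a measurable family $(\Xi_t)$ of measures on $\T$, with values in the positive semidefinite $3\times3$ matrices, such that
\begin{align}
\partial_tj+\partial_x\big((\Pi+\Xi)e_1\big)&=0\quad\text{in distributions on }(0,T)\times\T,\label{momentum}\\
E(f_t)+\tfrac12\tr\Xi_t(\T)&\le E(f_0)+\Delta\quad\text{for a.e. }t.\label{energy}
\end{align}
\end{defi}

If $\int|v|\,q<\infty$, then~\eqref{momentum} holds with $\Xi=0$, and $\cal E(f)=\sup_tE(f_t)-E(f_0)$. If $\int|v|^2q<\infty$, then $\cal E(f)=0$.

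\subsection{Main Results on large deviation}
For an admissible pair let
\[
\cal R_\lambda(f,q)=H(f_0|\nu)+\Ent\big(q\,\big|\,\cal K_\lambda[f]\big)+\beta_*\,\cal E(f),
\]
and let $\cal R_\lambda=+\infty$ on the rest of $\cal S$.

\begin{theorem}[Large deviation principle]\label{main}
There is a sequence $\lambda^*_N\to\infty$, depending only on $B,\nu,T$, with the following property. Suppose that $\lambda_N\le\lambda_N^*$ and $\lambda_N\to\lambda\in\N\cup\{\infty\}$. Then $\cal R_\lambda$ has compact level sets, and for every closed $\cal C\subset\cal S$ and every open $\cal O\subset\cal S$,
\begin{align*}
\limsup_{N\to\infty}\frac1N\log\P\big((\mu^N,w^N)\in\cal C\big)&\le-\inf_{\cal C}\cal R_\lambda,\\
\liminf_{N\to\infty}\frac1N\log\P\big((\mu^N,w^N)\in\cal O\big)&\ge-\inf_{\cal O}\cal R_\lambda .
\end{align*}
The upper bound does not require $\lambda_N\le\lambda^*_N$.
\end{theorem}

By contraction, $\mu^N$ alone satisfies the large deviation principle with rate $\inf_q\cal R_\lambda(f,q)$. For $\lambda=\infty$, the zeros of this rate are weak solutions of~\eqref{boltz} starting from $\nu$.

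\begin{defi}[Regular pairs]
Let $\lambda<\infty$. An admissible pair is \emph{regular} if $f_0$ is bounded with compact support and $q=\eta\,\cal K_\lambda[f]$, where $\eta\ge0$ is symmetric, bounded, compactly supported and continuous almost everywhere.
\end{defi}

On regular pairs $\cal E=0$, so the rate has the predicted form~\eqref{predicted}.

\begin{theorem}[Approximation by bounded perturbations]\label{approx}
Let $\lambda<\infty$ and $\cal R_\lambda(f,q)<\infty$. There are regular pairs $(f^n,q^n)$ such that $f^n\to f$ in $\cal W$, $q^n\to q$ in $L^1$, and $\limsup_n\cal R_\lambda(f^n,q^n)\le\cal R_\lambda(f,q)$.
\end{theorem}

\begin{remark}\label{hs}
The condition $\gamma>0$ is used only to prove $\int q\log_+(1/|u|)<\infty$ in Lemma~\ref{logs}. For $B(r)=r$ without cutoff, our proofs give the upper bound, and the lower bound at every pair for which this integral is finite.
\end{remark}

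\subsection{Example}
A gas at rest can keep a non-uniform pressure at finite cost. Throughout the paper, $\psi$ denotes a fixed smooth, radial, compactly supported probability density on $\R^3$ with identity covariance and $\psi(0)>0$.

\begin{prop}\label{example}
Let $m$ be the probability density proportional to $\br v^{-6}$, and let $\alpha>0$ satisfy $\alpha\psi\le m/2$. Put $f_t(x,v)=m(v)+\alpha\sin(2\pi x)\psi(v)$ for all $t$. Then $\cal E(f)=\alpha/2$, and there is $q$ with $\cal R_\lambda(f,q)<\infty$ for every $\lambda\le\infty$.
\end{prop}

\section{A Priori Bounds and Passing to the Limit}\label{sec:bounds}

\subsection{Estimates on crossings}

\begin{lemma}[Interaction estimate]\label{interaction}
For $g,h\in\cal W$,
\[
\int_{\cal J}|u^1|\,|g\,h_*|\le\|g\|_{\cal W}\sup_t\|h_t\|_1+\|h\|_{\cal W}\sup_t\|g_t\|_1 .
\]
In particular, $\cal K_\lambda:\cal W\to L^1(\cal J)$ is continuous when $\lambda<\infty$.
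\end{lemma}

\begin{proof}
Consider the free trajectories issued from $(x,v)$ and $(x_*,v_*)$. Let $P(t)$ be the product of $|g|$ along the first and $|h|$ along the second. The fractional part of $\operatorname{sgn}(u^1)(x-x_*+u^1t)$ increases at speed $|u^1|$ and drops by one at each meeting time. Integrating it by parts against $P$ gives
\[
\sum_{\text{meeting times}}P(t)\le P(0)+\int_0^T|P'|+\big(|v^1|+|v^1_*|\big)\int_0^TP .
\]
We integrate over $(x,v,x_*,v_*)$. The left side becomes $\int|u^1||gh_*|$, and the right side is at most the stated bound.
\end{proof}

The next lemma replaces the molecular chaos hypothesis. It holds for every trajectory of the particle system. Divide $[0,T]$ into \emph{slices} of equal length $\tau<1/16$. In each slice, keep the particles with $|v^1|\le\tau^{-1/2}$ at its beginning, and let them fly freely until its end. Let $\chi^{N,\tau}$ be the crossing measure of these fictitious flights. Set
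\[
\eps_N(\tau)=\sup_{t,x}\mu^N_t\big(\{(y,v):|y-x|\le2\sqrt\tau\}\big).
\]

\begin{lemma}\label{count}
We have $\|\chi^{N,\tau}\|\le T/\tau$ and $\|\chi^N-\chi^{N,\tau}\|\le12\,\eps_N(\tau)\big(\|w^N\|+TE^N\big)$.
\end{lemma}

\begin{proof}
Two fictitious flights cross at most once, which gives the first bound.

Let $n=N\|w^N\|$ be the number of collisions. Cut the trajectory of each particle at the ends of the slices, at its collisions, and whenever it has travelled the distance $\sqrt\tau$ since the last cut. We take the resulting pieces open on the left in time. A piece that ends with a cut of the third kind satisfies $\int|v|^2\diff t\ge1$, so there are at most $2NTE^N$ such cuts. Call a piece \emph{broken} if it does not last a whole slice. There are at most $4n+4NTE^N$ broken pieces.

Two pieces cross at most once. If they cross and one of them is broken, we charge the crossing to the piece that starts later, choosing a broken one in case of a tie. The charged piece is always broken. When it starts, the other particle is within distance $2\sqrt\tau$ and is already on, or just beginning, the piece that will be crossed. So a broken piece is charged at most $N\eps_N(\tau)$ times.

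The unbroken pieces are fictitious flights. At most $2n$ fictitious flights are not of this form, and each of them crosses at most $N\eps_N(\tau)$ others. Since a crossing has mass $2/N^2$, the second bound follows.
\end{proof}

\subsection{Exponential estimates}
For $K\in\N$ let $\theta_K=e^{-K}/3$.

\begin{lemma}\label{expo}
Let $\varphi$ and $F$ be bounded and measurable on $X$ and $\cal J$, and let $0\le\beta'<\beta_*$. Each of the following variables $W$ satisfies $\E e^{NW}\le1$:
\begin{gather}
\br{\varphi,\mu^N_0}+\beta'E^N-\log\br{e^{\varphi+\beta'|v|^2/2},\nu}+\br{F,w^N}-\br{e^F-1,\kappa^N},\label{W1}\\
\br{\varphi,\mu^N_t}-\log\br{e^\varphi,C_0M},\label{W2}\\
Kw^N(a\le\theta_K)-w^N(a>\theta_K)-\log C_0 .\label{W3}
\end{gather}
\end{lemma}

\begin{proof}
By convexity we may assume that $F$ is symmetric. At a crossing, $e^{N\br{F,w^N}}$ is multiplied by a factor whose conditional mean is
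\[
1+\frac1N\int(e^F-1)p_{\lambda_N}\diff\sigma\le\exp\Big(\frac1N\int(e^F-1)p_{\lambda_N}\diff\sigma\Big).
\]
Hence $\exp N(\br{F,w^N}-\br{e^F-1,\kappa^N})$ has mean at most one, given the initial state. This proves the claim for~\eqref{W1}. For~\eqref{W2}, the law at time $t$ is at most $(C_0M)^{\otimes N}$ by stationarity.

Now let $F=K$ on $\{a'\le\theta_K\}$ and $F=-1$ elsewhere. Under $\diff\sigma$ the variable $a'$ is uniform, and $p_\lambda$ is nondecreasing in $a'$. Since $e^K\theta_K+e^{-1}<1$, we get $\int(e^F-1)p_\lambda\diff\sigma\le0$. So $e^{N\br{F,w^N}}$ has mean at most one for the stationary process. By time reversal the same is true with $a$ in place of $a'$. The density of $\P$ with respect to the stationary law is at most $C_0^N$, which proves the claim for~\eqref{W3}.
\end{proof}

\subsection{Passing to the limit}

\begin{prop}\label{limit}
Let $\lambda_N\to\lambda\le\infty$. Let $\cal A_N$ be events with $\limsup_NN^{-1}\log\P(\cal A_N)\ge-A$, where $A<\infty$. Then, along a subsequence, one can choose one trajectory in each $\cal A_N$ so that
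\[
(\mu^N,w^N,\chi^N)\to(f,q,|u^1|ff_*)\qquad\text{and}\qquad\cal R_\lambda(f,q)\le A .
\]
\end{prop}

\begin{proof}
Let $\cal J^\circ=\{u^1\ne0\}$ and $U_R=\{|v|+|v_*|>R\text{ or }|u^1|<1/R\}$. We use countably many of the variables in Lemma~\ref{expo}. We take $\beta'$ rational, $t/T$ dyadic, and $\varphi$ in a countable dense subset of $C_0(X)$ that contains $0$. For $F$ we take $0$, the functions $K\one_{\{a>\theta_i\}}$ and $K\one_{U_R\cap\{a>\theta_i\}}$ with $K,i,R\in\N$, and a countable subset of $C_c(\cal J^\circ)$ that is dense for uniform convergence with a common compact support.

By Markov's inequality, one of the first $k$ variables exceeds $A+1/k$ with probability at most $ke^{-N(A+1/k)}$. So we can choose trajectories in $\cal A_N$, along a subsequence, such that $\limsup_NW\le A$ for each of these variables. The rest of the proof is deterministic, and we extract further subsequences freely.

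\proofstep{Step 1: the number of collisions}
By~\eqref{W1}, $E^N$ is bounded. So $E^N\to\bar E$, and $\mu^N_t\to f_t$ for dyadic $t/T$. By~\eqref{W2}, $H(f_t|M)\le A+\log C_0$, and these $f_t$ are uniformly integrable. Let $\tau=2^{-k}T$. The fraction of particles that travel more than $\sqrt\tau$ during a given slice is at most $2E^N\tau$. Therefore
\begin{equation}\label{small}
\lim_{\tau\to0}\limsup_N\eps_N(\tau)=0 .
\end{equation}
Using~\eqref{W3}, then~\eqref{W1} with $p_\lambda\le C_B/a$, and then Lemma~\ref{count}, we get
\[
\|w^N\|\le C+2w^N(a>\theta_1)\le C+C\|\chi^N\|\le C+CT/\tau+C\eps_N(\tau)\big(1+\|w^N\|\big).
\]
Choosing $\tau$ small shows that $\|w^N\|$ is bounded.

\proofstep{Step 2: the crossings}
Let $f^\tau$ be, on the slice starting at $t$, the free evolution of $f_t\one_{\{|v^1|\le\tau^{-1/2}\}}$. On this slice, the integral of a bounded continuous function against $\chi^{N,\tau}$ is the integral against $\mu_t^N\otimes\mu^N_t$ of a bounded function that is continuous almost everywhere. As $f_t$ has a density, $\chi^{N,\tau}\to|u^1|f^\tau f^\tau_*$. By Lemma~\ref{count} and~\eqref{small}, these functions converge in $L^1$ to some $\chi$ as $\tau\to0$, and $\chi^N\to\chi$ weakly.

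\proofstep{Step 3: the flux}
By~\eqref{W3} and~\eqref{W1},
\[
\limsup_Nw^N(U_R)\le\frac Ci+\frac{A+Ce^K\theta_i^{-1}\chi(U_R)}K .
\]
Let $R$, then $K$, then $i$ tend to infinity. It follows that $w^N$ converges to a symmetric measure $q$ carried by $\cal J^\circ$. For $F\in C_c(\cal J^\circ)$ we have $\br{e^F-1,\kappa^N}\to\br{e^F-1,\frac12p_\lambda\chi}$. We pass to the limit in~\eqref{W1} and take the supremum over $\varphi$, $F$ and $\beta'$. The variational formulas for $H$ and $\Ent$ give
\begin{equation}\label{costbound}
H(f_0|\nu)+\beta_*\big(\bar E-E(f_0)\big)+\Ent\big(q\,\big|\,\tfrac12p_\lambda\chi\big)\le A .
\end{equation}
In particular $q\in L^1(\cal J)$.

\proofstep{Step 4: the equations}
For $\varphi\in C_b(X)$ put $\varphi^t_s(x,v)=\varphi(x+v^1(t-s),v)$. Then
\[
\br{\varphi,\mu^N_t}=\br{\varphi^t_0,\mu^N_0}+\br{\one_{\{s\le t\}}\sL[\varphi^t],w^N}.
\]
Since $q$ has a density, $\mu^N_{t_N}\to f_t$ whenever $t_N\to t$, where $f$ is the solution of~\eqref{balance} with datum $f_0$. So $\mu^N\to f$ uniformly in time, $E(f_t)\le\bar E$, and $(f,q)$ is admissible. Also $f^\tau\to f$ in $L^1$. Hence $\chi=|u^1|ff_*$ and $\frac12p_\lambda\chi=\cal K_\lambda[f]$.

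Finally, the matrix measures $\diff t\int v\otimes v\,\mu_t^N(\diff x,\diff v)$ converge to a limit $(\Pi_t+\Xi_t)\diff t$ with $E(f_t)+\frac12\tr\Xi_t(\T)=\bar E$. By Fatou's lemma $\Xi$ is positive semidefinite. The particle system conserves momentum locally, and its momentum density converges to $j$ because the energy is bounded. This gives~\eqref{momentum}. Thus $\cal E(f)\le\bar E-E(f_0)$, and~\eqref{costbound} completes the proof.
\end{proof}

\section{Approximation of the paths of finite cost}\label{sec:approx}
Let $\Psi(y,k)=y\log_+(y/k)$, with $\Psi(0,k)=0$. This function is convex, homogeneous of degree one and nonincreasing in $k$. We call $k\ge0$ a \emph{reference} for $q$ if $\int\Psi(q,k)<\infty$. If $k$ is a reference and $\Phi\ge0$, we have two rules.
\begin{itemize}
\item[(R1)] If $\int k\Phi<\infty$, then $\log_+\Phi\in L^1(q)$. Indeed $q\log_+\Phi\le\Psi(q,k)+k\Phi$.
\item[(R2)] If $\log_+\Phi\in L^1(q)$ and $k\le\Phi\tilde k$ holds $q$-a.e., then $\tilde k$ is a reference.
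\end{itemize}
We shall also use the elementary bound
\begin{equation}\label{neg}
y\log_+(1/y)\le y|v|+e^{-|v|}.
\end{equation}

\subsection{Logarithmic moments of the flux}
Given an admissible pair, let $\Gamma$ be the free function with initial value
\[
\Gamma_0(x,v)=f_0(x,v)+\int_0^T|\sT f|(s,x+v^1s,v)\diff s .
\]
Then $f\le\Gamma$ and $\Gamma_0\in L^1(X)$. Let $\bar q=\int q\diff t\diff x$.

\begin{lemma}\label{logs}
Let $\lambda\le\infty$ and $\cal R_\lambda(f,q)<\infty$. Then the functions
\[
\log\frac1a,\quad\log\frac1{a'},\quad\log_+\frac1{|u|},\quad\log\br v,\quad\log(1+\log_+\Gamma)
\]
belong to $L^1(q)$, and $B_\lambda$ is a reference for $\bar q$.
\end{lemma}

\begin{proof}
Below, $Z$ denotes nonnegative elements of $L^1(q)$ that may change. For fixed $v_*$, let $\mathsf Rg(n,s)$ be the integral of $g$ over the plane $\{v:u\cdot n=s\}$. By~\eqref{sphere} and polar coordinates, for $g,k\ge0$,
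\begin{equation}\label{radon}
\begin{gathered}
\int g(v)k(v')\diff v\diff\sigma\le2\int_{S^2\times\R}\mathsf Rg(n,s)\,k(v_*+sn)\diff n\diff s,\\
\int_{S^2\times\R}k(v_*+sn)\diff n\diff s=\frac1{2\pi}\int\frac{k(z)}{|z-v_*|^2}\diff z .
\end{gathered}
\end{equation}

\proofstep{Step 1: the outgoing direction}
Since $q$ and $\Ent(q|\cal K_\lambda[f])$ are finite, $\cal K_\lambda[f]$ is an integrable reference. So is $k_0=B(|u|)(1\wedge\lambda a)ff_*$, because $\int(1\wedge\lambda a')\diff\sigma\ge1/2$. As $k_0$ does not depend on $\sigma$, (R1) applies to every $\Phi$ whose average in $\sigma$ is bounded. Hence
\begin{equation}\label{out}
\log\frac1{a'},\quad\log\frac{|u|}{|v'^1-v^1_*|},\quad\log_+\frac{\br v\vee\br{v_*}}{\br{v'}}\quad\in L^1(q).
\end{equation}
For the first two ratios we take square roots and use that $\sigma^1$ is uniform. For the third we use that the mean of $1/|z|$ over a sphere of center $c$ and radius $r$ is $1/(|c|\vee r)$. The same statements hold with $v_*'$ in place of $v'$.

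\proofstep{Step 2: the incoming direction}
For $g=|u|^{-3}$ we have $\mathsf Rg=2\pi/|s|$. So~\eqref{radon} and Lemma~\ref{interaction} give
\[
\int k_0\,\frac{f'}f\Big(\frac{|v'^1-v_*^1|}{|u|}\Big)^4\le C\int|u|^{-3}|v'^1-v^1_*|^4f'f_*\le C\int|u^1|ff_*<\infty .
\]
By (R1) and~\eqref{out}, $\log(f'/f)\le Z$. In the same way, and by the symmetry of $q$, the logarithms of $f'_*/f$, $f'/f_*$ and $f'_*/f_*$ are at most $Z$.

Let $\varphi_K(y)=(-K)\vee(\log y)\wedge K$ and $\Phi_K(y)=\int_0^y\varphi_K$. Then $\sL[\varphi_K(f)]\le2Z$, and the chain rule along free trajectories gives
\[
\int\Phi_K(f_t)-\int\Phi_K(f_0)=\int_{\{s\le t\}}\sL[\varphi_K(f)]\,q .
\]
We have $-y-y\log_+(1/y)\le\Phi_K(y)\le y\log_+y$. By~\eqref{neg}, the left side is bounded below uniformly in $K$ and $t$. Fatou's lemma, applied to each side, yields
\begin{equation}\label{entropy}
\sup_t\int f_t\log_+f_t<\infty,\qquad\sL[\log f]\in L^1(q).
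\end{equation}
Now $\sL[\log f]$ is the sum of $\log(f'/f)$ and $\log(f'_*/f_*)$, and both terms are at most $Z$. So both are integrable. The same holds for $\log(f'/f_*)$, and therefore
\begin{equation}\label{ratio}
\log(f/f_*)\in L^1(q).
\end{equation}

By (R2), \eqref{out} and~\eqref{entropy}, the function $a'|u|f'f'_*$ is a reference. Applying $\iota$,
\[
\int a^{-1/2}a'|u|f'f'_*=\int(a')^{-1/2}|u^1|ff_*<\infty .
\]
Thus $\log(1/a)\in L^1(q)$. Consequently $aB(|u|)ff_*$ and $|u^1|ff_*$ are references. Since $aB(|u|)|u|^{-\gamma}\le C_B|u^1|$, we also obtain $\log_+(1/|u|)\in L^1(q)$.

\proofstep{Step 3: large velocities and large densities}
Let $Y\ge0$ be free, with $\sup_t\br{Y_t,f_t}<\infty$. Lemma~\ref{interaction}, applied to $f\one_{\{Y>R\}}$, gives $\int_{\{Y\wedge Y_*>R\}}|u^1|ff_*\le C/R$. By (R1) with $\Phi=\sqrt{Y\wedge Y_*}$,
\begin{equation}\label{min}
\log_+(Y\wedge Y_*)\in L^1(q).
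\end{equation}

Let $\ell=K\wedge\log\br v$. By~\eqref{out}, both $\ell'$ and $\ell_*'$ are at least $\ell\vee\ell_*-Z$, so $\sL[\ell]\ge|\ell-\ell_*|-2Z$. On the other hand $\int\sL[\ell]q\le\br{\ell,f_T}\le C$. Letting $K\to\infty$ gives $\log(\br v/\br{v_*})\in L^1(q)$. Together with~\eqref{min} for $Y=\br v$, this shows $\log\br v\in L^1(q)$.

By Lemma~\ref{interaction}, $\int|u^1|\br v^{-1}\Gamma f_*<\infty$. So (R1) gives $\log(\Gamma/f)\in L^1(q)$, and then $\log(\Gamma/\Gamma_*)\in L^1(q)$ by~\eqref{ratio}. Take $Y=\log_+\Gamma$. Since $fY\le f\log_+f+\Gamma$, we may use~\eqref{min}. Hence
\[
\log(1+Y)\le\log(1+Y\wedge Y_*)+|Y-Y_*|\in L^1(q).
\]

\proofstep{Step 4: the velocity marginal}
Let $G(v)=\int\Gamma_0\diff x$. We have $\int\Gamma\Gamma_*\diff t\diff x\le(T+1/|u^1|)GG_*$. By Jensen's inequality and (R2), both $B_\lambda GG_*$ and $GG_*$ are references for $\bar q$. It remains to show that $Y:=\log_+G$ belongs to $L^1(q)$.

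We use the Radon transform inequality of Oberlin and Stein~\cite{OS}:
\[
\|\mathsf Rg\|_{L^4(S^2\times\R)}\le C\|g\|_{L^{4/3}(\R^3)} .
\]
With~\eqref{radon} and H\"older's inequality it gives, for every $v_*$,
\[
\int G^{3/4}(G')^{3/4}|v'-v_*|^{3/2}\diff v\diff\sigma\le C\|G\|_1^{3/2}.
\]
We apply (R1) with $k=GG_*$ and $\Phi=G^{-1/4}(G')^{3/4}|v'-v_*|^{3/2}$. Since $\log_+(1/|v'-v_*|)\in L^1(q)$ by Steps~1 and~2, we get $Y'\le Y/3+Z$. In particular $Y\wedge K-Y'\wedge K\ge-Z$. By~\eqref{balance},
\[
2\int(Y\wedge K-Y'\wedge K)\,q\le\br{Y,f_0}\le\int f_0\log_+f_0+\|G\|_1 .
\]
Fatou's lemma gives $Y-Y'\in L^1(q)$. As $\frac23Y\le Y-Y'+Z$, the proof is complete.
\end{proof}

\subsection{Convergence of the cost}
In the rest of this section $\lambda<\infty$ and $\cal K=\cal K_\lambda$.

\begin{lemma}\label{conv}
Let $f^n\to f$ in $\cal W$ and $q^n\to q$ in $L^1$ be nonnegative, with $\Ent(q|\cal K[f])<\infty$. Suppose that $\Psi(q^n,\cal K[f^n])\le D_n$, where $D_n$ converges in $L^1$ to a function that vanishes on $\{q=0\}$. Then $\Ent(q^n|\cal K[f^n])\to\Ent(q|\cal K[f])$.
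\end{lemma}

\begin{proof}
The integrands lie between $0$ and $D_n+\cal K[f^n]$, and this bound converges in $L^1$ by Lemma~\ref{interaction}. Along subsequences, the integrands converge almost everywhere. This is clear where $\cal K[f]>0$. Elsewhere $q=0$ and the bound tends to zero. We conclude by generalized dominated convergence.
\end{proof}

By the same argument and~\eqref{neg}, $\int f_0^n\log f^n_0\to\int f_0\log f_0$ if $\br vf^n_0\to\br vf_0$ in $L^1$ and $f^n_0\log_+f^n_0$ is dominated by a sequence that converges in $L^1$.

\subsection{Construction of the regular paths}

\begin{proof}[Proof of Theorem~\ref{approx}]
Fix $\Delta$ and $\Xi$ satisfying~\eqref{momentum} and~\eqref{energy}. We modify $(f,q,\Xi)$ several times, and allow the mass of $f$ to differ from one until the end.

Steps~1--3 preserve~\eqref{balance}, \eqref{momentum} and~\eqref{energy}, with the same $\Delta$. As its parameter tends to zero, each of these modifications converges in $\cal W\times L^1$, and its initial datum converges in $L^1(\br v^2\diff x\diff v)$. The new initial data are sums of averages of translates of fixed functions. So Jensen's inequality provides the domination just mentioned, and $\int f_0\log(f_0/\nu)$ converges. In each of these steps it remains only to find $D_n$.

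\proofstep{Step 1: a free background}
Let
\[
b=\frac{\Gamma}{\br v^2(1+\log_+\Gamma)} .
\]
This function is free and has finite mass, energy and entropy. We replace $f$ by $f+\eps(b+\br v^{-6})$, keeping $q$ and $\Xi$. Lemma~\ref{conv} applies with $D_n=\Psi(q,\cal K[f])$. By Lemma~\ref{logs} and (R2), the function
\[
k_1=B_\lambda\,\frac{|u^1|}{\br v\br{v_*}}\,bb_*
\]
is a reference for $q$. We now fix $\eps$, and in Step~2 the letter $f$ still denotes the original path.

\proofstep{Step 2: translations}
Extend $f$ to negative times as a free function, and extend $q$ and $\Xi$ by zero. Since $t\mapsto j_t$ is continuous in $L^1$, all three relations persist. Let $\phi$ be a smooth probability density with compact support in $(0,1)^2$, and write
\[
h^\delta(t,x,\cdot)=\int h(t-\delta s,x-\delta y,\cdot)\,\phi(s,y)\diff s\diff y .
\]
Let $\vartheta$ be a smooth, compactly supported probability density that is positive on $[-1,1]$. Define the free function
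\[
b_\delta(t,x,v)=\int b(t,x-\delta\br vy,v)\,\vartheta(y)\diff y .
\]
The new triple is $\big(f^\delta+\eps(b_\delta+\br v^{-6}),\,q^\delta,\,\Xi^\delta\big)$. Note that $E(f^\delta_0)=E(f_0)$ and $\Xi^\delta_0=0$.

Since $b$ is free, the translation by $(\delta s,\delta y)$ moves $b$ and $b_*$ in space by $\delta(y-v^1s)$ and $\delta(y-v_*^1s)$. The map $(s,y)\mapsto(y-v^1s,y-v_*^1s)$ has Jacobian $|u^1|$. It sends $(0,1)^2$ into $[-\br v,\br v]\times[-\br{v_*},\br{v_*}]$. Therefore
\[
(bb_*)^\delta\le C\,\frac{\br v\br{v_*}}{|u^1|}\,b_\delta(b_\delta)_*,\qquad\text{that is,}\qquad k_1^\delta\le C\,\cal K[b_\delta],
\]
with $C$ independent of $\delta$. By Jensen's inequality, Lemma~\ref{conv} applies with the bound $\Psi(q,\eps^2k_1/C)^\delta$.

We fix $\delta$ and call the new triple $(f,q,\Xi)$. Now $\Xi$ is smooth and $f\ge\eps\br v^{-6}$. The function $f$ and each of its $(t,x)$-derivatives are bounded by an element of $L^1(\br v^2\diff v)$. For $b_\delta$ this holds because $\partial_t=-v^1\partial_x$ and the smoothing scale is $\delta\br v$. The new $q$ is at most a constant times the old $\bar q$, so Lemma~\ref{logs} gives
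\begin{equation}\label{tails}
\int q\,\big(\log\br v+\log_+(q/B_\lambda)\big)<\infty .
\end{equation}

\proofstep{Step 3: boosts}
For $z\in\R^3$, substitute $(x-z^1t,v-z,v_*-z)$ for $(x,v,v_*)$ in $f$, $q$ and $\Xi$. This leaves $B_\lambda$ unchanged. It preserves~\eqref{balance}, and by conservation of mass it preserves~\eqref{momentum}. We average over $z$ with a smooth even density supported in a small ball. This adds the same constant to $E(f_t)$ for all $t$, so~\eqref{energy} is preserved.

By~\eqref{tails}, $k_2=B_\lambda\br v^{-6}\br{v_*}^{-6}$ is a reference for $q$. The average of $k_2$ is at most $Ck_2$, and the average of $f$ is at least $\br v^{-6}/C$. So Lemma~\ref{conv} applies, the bound being the average of $\Psi(q,k_2/C)$.

We fix the averaging and rename the triple once more. The bounds on derivatives and~\eqref{tails} persist, and $\Xi_0=0$. In addition, $f$ and its $(t,x)$-derivatives are now bounded and continuous.

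\proofstep{Step 4: carriers of the hidden stress}
Let $\eps'>0$, and let $\omega$ be a smooth probability density on $\T$ with $\int\beta\omega\le\beta_*+\eps'$. Let $d(t)\ge0$ be the right side of~\eqref{energy} minus the left side. It is smooth, and $d(0)=\Delta$. Put
\[
\widehat\Xi=\Xi+\eps'\,\mathrm{Id}+2d(t)\,\omega(x)\,e_2\otimes e_2 .
\]
This field is smooth and positive definite, and it satisfies~\eqref{momentum}. Also $\int\tr(\Pi+\widehat\Xi)\diff x$ is constant in time. So there is a smooth function $J$ on $[0,T]\times\T$ with
\begin{equation}\label{heat}
\partial_t\tfrac12\tr(\Pi+\widehat\Xi)+\partial_xJ=0 .
\end{equation}

The function $g(t,x,z)=(\det\widehat\Xi)^{-1/2}\psi(\widehat\Xi^{-1/2}z)$ is an even probability density in $z$ with covariance $\widehat\Xi$. It is supported in a fixed ball $\{|z|\le A_0\}$, with $A_0\ge2$, and is bounded below on a smaller ball. Let $P$ range over the eleven polynomials $1$, $v^i$, $v^iv^k$ and $\frac12v^1|v|^2$. Choose smooth functions $\psi_P$, supported in the smaller ball, that form a dual family to them. Let $\zeta_R(v)=\zeta(v/R)$, where $\zeta$ is smooth and $\one_{\{|v|\le1\}}\le\zeta\le\one_{\{|v|\le2\}}$. Set
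\[
c_P=R^{2-\deg P}\int P(1-\zeta_R)f\diff v\quad\text{if }\deg P\le2,\qquad c_P=\frac1R\Big(J-\int P\zeta_Rf\diff v\Big)\quad\text{if }\deg P=3.
\]
By dominated convergence, all $c_P$ tend to zero in $C^1([0,T]\times\T)$ as $R\to\infty$. So for large $R$ the function
\[
h^R(t,x,v)=R^{-5}\Big(g+\sum_Pc_P\psi_P\Big)(t,x,v/R)
\]
is nonnegative, and $\|h^R\|_{\cal W}\le C/R$. By construction, the moments of $\zeta_Rf+h^R$ against $1$, $v$, $v\otimes v$ and $\frac12v^1|v|^2$ are
\[
\rho+R^{-2},\qquad j,\qquad\Pi+\widehat\Xi,\qquad J .
\]
With $V=A_0R$, define
\[
f^R=\zeta_Rf+h^R+R^{-6}\one_{\{|v|\le V\}} .
\]
Then $f^R\to f$ in $\cal W$. By conservation of mass, \eqref{momentum} and~\eqref{heat}, the function $\sT f^R$ is orthogonal to $1,v,|v|^2$ at every $(t,x)$.

The data $f^R_0$ are uniformly bounded, and $\br vf^R_0\to\br vf_0$ in $L^1$. So Assumption~\ref{initial} gives
\begin{equation}\label{initcost}
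\lim_R\int f^R_0\log\frac{f^R_0}\nu-\int f_0\log\frac{f_0}\nu=\frac12\int\beta\tr\widehat\Xi_0\diff x\le\beta_*\Delta+C\eps' .
\end{equation}

\proofstep{Step 5: the flux}
Let $\cal G_R=\{q\le RB_\lambda,\ |v|^2+|v_*|^2\le R^2\}$. By~\eqref{tails},
\[
\|q\one_{\cal G_R^c}\|_1=o(1/\log R).
\]
Choose a continuous symmetric function $\eta_R$ with values in $[0,R]$, supported in $\{|v|^2+|v_*|^2\le4R^2\}$, such that $\|\eta_RB_\lambda-q\one_{\cal G_R}\|_1\le1/R$. The error
\[
S=\sT f^R-\sL^*(\eta_RB_\lambda)
\]
is continuous, supported in $\{|v|\le V\}$, bounded by $R^C$, and orthogonal to $1,v,|v|^2$. On $\cal G_R$ all four speeds are at most $R$, so
\[
S=\zeta_R\sL^*(q\one_{\cal G_R^c})+\sL^*(q\one_{\cal G_R}-\eta_RB_\lambda)+\sT h^R,\qquad\|S\|_1=o(1/\log R).
\]
Lemma~\ref{inverse} provides $c\ge0$ with $\sL^*c=S$, $\|c\|_1=o(1/\log R)$ and $c\le R^C$. Put $q^R=\eta_RB_\lambda+c$. Then $\sT f^R=\sL^*q^R$.

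Where $c>0$, we have $|u|\ge\eps_0V$ and $a,a'\ge\eps_0/2$, so $B_\lambda\ge R^{-C}$ by Assumption~\ref{kernel}. Also $f^R\ge R^{-6}$ on $\{|v|\le V\}$. Hence $q^R=\eta\,\cal K[f^R]$, where $\eta\le R^C$ is symmetric, compactly supported and continuous almost everywhere.

The function $r=|q^R-q\one_{\cal G_R}|$ has integral $o(1/\log R)$. Where $q^R\le2q\one_{\cal G_R}$ we use that $\cal K[f^R]\ge\cal K[f]$ on $\cal G_R$. Elsewhere $q^R\le2r$. This gives
\[
\Psi(q^R,\cal K[f^R])\le\Psi(2q,\cal K[f])+Cr\log R .
\]
By Lemma~\ref{conv}, $\Ent(q^R|\cal K[f^R])\to\Ent(q|\cal K[f])$.

Finally we divide $f^R$ and $q^R$ by the mass of $f^R$. The result is a regular pair. The mass is as close to one as we wish, so the cost changes arbitrarily little. In view of~\eqref{initcost}, the theorem follows by taking $\Delta$ close to $\cal E(f)$, choosing the parameters of Steps~1--4 small one after another, and then taking $R$ large.
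\end{proof}

\section{Proofs of Large deviation}\label{sec:ldp}

\begin{lemma}[Uniqueness]\label{unique}
Let $\lambda<\infty$, and let $\eta$ be bounded and compactly supported. Two solutions $f,g\in\cal W$ of $\sT h=\sL^*(\eta\,\cal K_\lambda[h])$ on $[0,s]$ with the same initial value coincide on $[0,s]$.
\end{lemma}

\begin{proof}
Suppose that $f_t=g_t$, and let $I=[t,(t+\tau)\wedge s]$. Let $D$ be the free function obtained by integrating $|\sT(f-g)|$ over $I$ along free trajectories. Then $|f-g|\le D$ on $I$. As in Section~\ref{sec:approx}, there is a free function $\Gamma\ge|f|+|g|$ with $\Gamma_0\in L^1$. Let $R$ bound the speeds on the support of $\eta$, and let $2R\tau<1$. Then
\[
\|D_0\|_1\le C\int_{I,\ |v|,|v_*|\le R}|u^1|D\,\Gamma_*\le C\|D_0\|_1\sup_x\int_{|y-x|\le2R\tau}\Gamma_0(y,v)\diff y\diff v .
\]
The supremum tends to zero with $\tau$. So $D=0$ for some $\tau>0$ that does not depend on $t$.
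\end{proof}

\begin{prop}[Lower bound at regular pairs]\label{regular}
Let $\lambda_N=\lambda<\infty$. For every regular pair $(f,q)$ and every open $\cal O\ni(f,q)$,
\[
\liminf_NN^{-1}\log\P\big((\mu^N,w^N)\in\cal O\big)\ge-\cal R_\lambda(f,q).
\]
\end{prop}

\begin{proof}
Fix an integer $A>\int|u^1|ff_*$. Define a law $\widetilde\P$ by sampling the initial particles from $f_0$, and using $\eta p_\lambda$ in place of $p_\lambda$ at the first $AN^2$ crossings. Let $s_N$ be the time of the last of these crossings, with $s_N=T$ if there are fewer. Let $Z_N=\diff\widetilde\P/\diff\P$. The ratio $f_0/\nu$ is bounded. Each perturbed crossing contributes to $Z_N^2$ a factor of conditional mean at most $1+C/N$. Hence $\E Z_N^2\le e^{CN}$.

We claim that $(\mu^N,w^N,\chi^N)\to(f,q,|u^1|ff_*)$ in probability under $\widetilde\P$. If not, the triple lies outside some open neighborhood of this point with probability at least $2\delta>0$, along a subsequence. Let $(F_i)$ be a sequence of continuous functions on $\cal J$, bounded by one, that separates measures. Under $\widetilde\P$, the martingale sums
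\[
m_N(F_i)=\br{\one_{\{t\le s_N\}}F_i,\ w^N-\eta\kappa^N}
\]
are centered with variance at most $C/N$. Let $\cal A_N$ be the event that the triple lies outside the neighborhood and $|m_N(F_i)|\le N^{-1/4}$ for all $i\le N^{1/4}$. Along the subsequence, $\widetilde\P(\cal A_N)\ge\delta$ for large $N$. By the Cauchy--Schwarz inequality, $\P(\cal A_N)\ge\delta^2e^{-CN}$.

Proposition~\ref{limit} gives trajectories in $\cal A_N$ with a limit $(g,r,|u^1|gg_*)$, where $(g,r)$ is admissible. We may add to $\cal A_N$ the condition that $\mu^N_0$ is within a slowly vanishing distance of $f_0$, so that $g_0=f_0$. We may also assume $s_N\to s$. Since $\eta p_\lambda$ is bounded and continuous almost everywhere, $r=\eta\,\cal K_\lambda[g]$ on $[0,s]$. By Lemma~\ref{unique}, $g=f$ on $[0,s]$. It follows that $\chi^N(t\le s_N)<A$ for large $N$, which forces $s_N=T$. So $(g,r)=(f,q)$, a contradiction. The claim is proved.

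In particular, with $\widetilde\P$-probability tending to one, there are fewer than $AN^2$ crossings. On this event, expanding the factors that come from crossings without collision gives
\[
\frac1N\log Z_N=\Big\langle\log\frac{f_0}\nu,\mu_0^N\Big\rangle+\br{\log\eta,w^N}+\br{1-\eta,\kappa^N}+O\Big(\frac{1+\|w^N\|}N\Big).
\]
The first term converges by the law of large numbers. In the second we bound $\log\eta$ by $\log(\eta\vee\delta)$, pass to the limit, and let $\delta\to0$. We find that, for each $\eps>0$, the event
\[
\big\{(\mu^N,w^N)\in\cal O,\ \log Z_N\le N(\cal R_\lambda(f,q)+\eps)\big\}
\]
has $\widetilde\P$-probability tending to one. Its $\P$-probability is then at least $\frac12e^{-N(\cal R_\lambda(f,q)+\eps)}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]\leavevmode
\proofstep{(Upper bound)}
Apply Proposition~\ref{limit} to $\cal A_N=\{(\mu^N,w^N)\in\cal C\}$. The limit $(f,q)$ belongs to $\cal C$, since $\cal C$ is closed.

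\proofstep{(Lower bound)}
If $\lambda<\infty$, then $\lambda_N=\lambda$ for large $N$. The bound follows from Theorem~\ref{approx} and Proposition~\ref{regular}.

For $\lambda=\infty$, let $(\cal O_i)$ be a countable base of $\cal S$, and write $\P_k$ for the law with truncation level $k$. By the finite case, there is an increasing sequence $N(k)\ge2C_Bk$ such that
\[
\frac1N\log\P_k\big((\mu^N,w^N)\in\cal O_i\big)\ge-\inf_{\cal O_i}\cal R_k-\frac1k\qquad\text{for }i\le k,\ N\ge N(k).
\]
Define $\lambda_N^*=\max\{k:N(k)\le N\}$. If $\lambda_N\le\lambda^*_N$, the last inequality holds with $k=\lambda_N$. Moreover, if $\cal R_\infty(f,q)<\infty$, then
\[
\cal R_k(f,q)\le\cal R_\infty(f,q)+\int q\Big(\log_+\frac1{ka}+\log_+\frac1{ka'}\Big),
\]
and the integral tends to zero by Lemma~\ref{logs}. We conclude by choosing $i$ with $(f,q)\in\cal O_i\subset\cal O$.

\proofstep{(Level sets)}
Let $\cal R_\lambda(f^k,q^k)\le A$ for all $k$. By the lower bound there are $N_k\uparrow\infty$ such that $(\mu^{N_k},w^{N_k})$ is within distance $1/k$ of $(f^k,q^k)$ with probability at least $e^{-N_k(A+1/k)}$. Proposition~\ref{limit}, applied to these events, shows that a subsequence of $(f^k,q^k)$ converges to a point where $\cal R_\lambda\le A$.
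\end{proof}

\begin{proof}[Proof of Proposition~\ref{example}]
Here $j=0$, the energy is constant, and $\Pi=(\text{const}+\alpha\sin2\pi x)\,\mathrm{Id}$. So~\eqref{momentum} forces $\Xi^{11}_t=(c(t)-\alpha\sin2\pi x)\diff x$, and positivity forces $c(t)\ge\alpha$. Thus $\Delta\ge\alpha/2$. Equality is attained by $\Xi=\alpha(1-\sin2\pi x)\,e_1\otimes e_1$.

Let $\psi_0=v^1\psi$ and $\psi_k(v)=2^{-4k}\psi_0(2^{-k}v)$. These functions have the same integrals against $1,v,|v|^2$, and $\|\psi_k\|_1\le C2^{-k}$. We have
\[
\sT f=\sum_{k\ge0}S_k,\qquad S_k=2\pi\alpha\cos(2\pi x)\,(\psi_k-\psi_{k+1}).
\]
Apply Lemma~\ref{inverse} to $S_k$ with $V=2^kV_0$ and $V_0$ large. We obtain $c_k\ge0$ with $\sL^*c_k=S_k$ and $\|c_k\|_1+\|c_k\|_\infty\le C2^{-k}$. Moreover $\cal K_\lambda[f]\ge2^{-C(k+1)}$ where $c_k>0$. The flux $q=\sum_kc_k$ is bounded, the pair $(f,q)$ is admissible, and
\[
\int\Psi(q,\cal K_\lambda[f])\le C\sum_k(k+1)2^{-k}<\infty .
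\]
Since $\|\cal K_\infty[f]\|_1$ and $H(f_0|\nu)$ are finite, so is $\cal R_\lambda(f,q)$.
\end{proof}

\appendix
\section{A right inverse of the collision divergence}\label{sec:app}
The construction adapts the classical Hilbert--Grad analysis of the linearized collision operator. What matters here is that the $L^1$ bound is invariant under scaling.

\begin{lemma}\label{inverse}
There are universal constants $\eps_0>0$ and $C$ with the following property. Let $V\ge1$. Let $S(t,x,v)$ be continuous, supported in $\{|v|\le V\}$, and orthogonal to $1,v,|v|^2$ for all $(t,x)$. Then there is a symmetric function $c\ge0$ on $\cal J$, continuous almost everywhere, such that
\[
\sL^*c=S,\qquad\|c\|_1\le C\|S\|_1,\qquad\|c\|_\infty\le C\|S\|_\infty .
\]
It vanishes unless all four speeds are at most $V$ and $|u|(a\wedge a')\ge\eps_0V$.
\end{lemma}

\begin{proof}
If $c_1$ solves the problem in the unit ball $\mathbb B$ for $S(t,x,V\cdot)$, then $V^{-3}c_1(t,x,v/V,v_*/V,\sigma)$ solves it for $S$. So we take $V=1$ and treat $(t,x)$ as a parameter.

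For $\eps\ge0$, let $\Omega_\eps$ be the set of $(v,v_*,\sigma)$ whose four velocities lie in $\mathbb B$ and for which $|u|(a\wedge a')\ge\eps$. On $L^2(\mathbb B)$ define the nonnegative self-adjoint operator
\[
\cal A_\eps\varphi=\sL^*\big(\one_{\Omega_\eps}\sL[\varphi]\big)=-4\int\one_{\Omega_\eps}\sL[\varphi]\diff v_*\diff\sigma=m_\eps\varphi+\mathsf K_\eps\varphi,
\]
where $m_\eps=4\int\one_{\Omega_\eps}\diff v_*\diff\sigma$. Use~\eqref{sphere} with the roles of $v$ and $v_*$ exchanged, and polar coordinates as in~\eqref{radon}. This shows that $\mathsf K_\eps$ has an integral kernel bounded by $C/|v-z|$. So $\mathsf K_\eps$ is Hilbert--Schmidt and bounded from $L^2$ to $L^\infty$. By dominated convergence $m_\eps$ is continuous and $\mathsf K_\eps$ preserves continuity. By density, $\mathsf K_\eps$ maps $L^2(\mathbb B)$ into $C(\mathbb B)$. As $\eps\to0$, we have $m_\eps\to m_0$ uniformly and $\mathsf K_\eps\to\mathsf K_0$ in Hilbert--Schmidt norm.

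We check that $\inf m_0>0$. If $|v_*|\le1/2$, then $|v'|^2+|v'_*|^2\le5/4$. The difference $|v'|^2-|v'_*|^2=|u|(v+v_*)\cdot\sigma$ is at most $3/4$ in absolute value for at least a third of the directions $\sigma$. For those directions, $v',v'_*\in\mathbb B$. Hence $\cal A_0$ is a compact perturbation of an invertible operator.

If $\cal A_0\varphi=0$, then $\sL[\varphi]=0$ almost everywhere on $\Omega_0$. The points $v,v',v_*,v_*'$ are the vertices of an arbitrary rectangle. So every mollification of $\varphi$ satisfies $y\cdot\nabla^2\varphi\,z=0$ for all $y\perp z$, in a slightly smaller ball. Its Hessian is then a scalar matrix, and hence constant. The kernel of $\cal A_0$ is therefore $\cal N=\operatorname{span}(1,v,|v|^2)$, and $\cal A_0$ is bounded below on $\cal N^\perp$. Every $\cal A_\eps$ vanishes on $\cal N$. We can thus fix $\eps_0>0$ such that $\cal A=\cal A_{\eps_0}$ is invertible on $\cal N^\perp$ and $\inf m_{\eps_0}>0$.

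Let $\mathsf P$ be the orthogonal projection onto $\cal N^\perp$, which is bounded on $L^\infty$. For bounded $h$, the function $\varphi=\cal A^{-1}\mathsf Ph$ satisfies
\[
\varphi=(\mathsf Ph-\mathsf K_{\eps_0}\varphi)/m_{\eps_0} .
\]
So $\cal A^{-1}\mathsf P$ is bounded on $L^\infty$ and preserves continuity. Being self-adjoint, it is also bounded on $L^1$.

Take $\varphi=\cal A^{-1}S$, which is continuous in $(t,x,v)$, and set
\[
c=2\,\one_{\Omega_{\eps_0}}\big(\sL[\varphi]\big)_+ .
\]
The reversal $\iota$ preserves $\Omega_{\eps_0}$ and changes the sign of $\sL[\varphi]$. Also $\sL^*(c\circ\iota)=-\sL^*c$. Hence
\[
\sL^*c=\tfrac12\sL^*(c-c\circ\iota)=\cal A\varphi=S .
\]
The remaining properties of $c$ follow from those of $\varphi$.
\end{proof}

\end{document}
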